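# Fusion products and Schur positivity for the classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove E. Feigin's conjectural presentation of the fusion product of two irreducible modules for $\mathfrak{sl}_{n+1}$ and $\mathfrak{sp}_{2n}$, in every rank. This implies the two-factor Schur positivity conjecture of Chari, Fourier and Sagaki for the symplectic groups, with no stable range restriction. For every classical group, including the spin groups, we prove Schur log-concavity: $V(\lambda)\otimes V(\mu)$ embeds in $V(\frac{\lambda+\mu}2)^{\otimes2}$ whenever $\frac{\lambda+\mu}2$ is integral. The proofs apply the Ohsawa–Takegoshi extension theorem to the degeneration of $G/B\times G/B$ to the tangent bundle of $G/B$.

## 1. Introduction

Let $G$ be a simply connected simple complex group with Lie algebra $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$. Let $\alpha_1,\dots,\alpha_n$ be the simple roots and $\omega_1,\dots,\omega_n$ the fundamental weights, and put $\rho=\sum\omega_i$. Write $V(\lambda)$ for the irreducible module of highest weight $\lambda$, and $e_\alpha,f_\alpha$ for root vectors.

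Howe, Lávička, Lee and Souček [HLLS] describe $V(\lambda)\otimes V(\omega_r)$ for the symplectic group outside the stable range, using a reciprocity between tensor products and branching. We consider two conjectures on the structure of $V(\lambda)\otimes V(\mu)$ for arbitrary $\lambda$ and $\mu$.

**Schur positivity conjecture.** *Let $\lambda,\mu,\lambda',\mu'$ be dominant weights with $\lambda+\mu=\lambda'+\mu'$. Suppose that*
$$|(\lambda'-\mu')(\alpha^\vee)|\le|(\lambda-\mu)(\alpha^\vee)|\tag{1}$$
*for all positive roots $\alpha$. Then $V(\lambda)\otimes V(\mu)$ embeds in $V(\lambda')\otimes V(\mu')$.*

In type A this conjecture is due to Lam, Postnikov and Pylyavskyy (see [DP]). In general it is the two-factor case of the conjecture of Chari, Fourier and Sagaki [CFS]. The case $\lambda'=\mu'$ is *Schur log-concavity*, first conjectured by Okounkov [Ok] in type A.

For the second conjecture, let $\mathfrak g[t]$ act on $V(\lambda)\otimes V(\mu)$ by evaluation at points $t_1\ne t_2$. This module is generated by $v_\lambda\otimes v_\mu$, so it is filtered by degree in $t$. The associated graded module is the Feigin–Loktev *fusion product* $V(\lambda)*V(\mu)$ [FL]. As a $\mathfrak g$-module it is isomorphic to $V(\lambda)\otimes V(\mu)$.

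**E. Feigin's conjecture** (see [Fo], [FlFL]). *The $\mathfrak g[t]$-module $V(\lambda)*V(\mu)$ has one generator $v$ and the defining relations*
$$\begin{gathered}\mathfrak n^+[t]\,v=t\mathfrak h[t]\,v=t^2\mathfrak n^-[t]\,v=0,\\ hv=(\lambda+\mu)(h)v,\qquad f_\alpha^{(\lambda+\mu)(\alpha^\vee)+1}v=0,\end{gathered}\tag{2}$$
$$(f_\alpha\otimes t)^{\min\{\lambda(\alpha^\vee),\,\mu(\alpha^\vee)\}+1}v=0,\tag{3}$$
*for all $h\in\mathfrak h$ and $\alpha>0$.*

### Previous results

- Schur log-concavity in type A was proved by Lam, Postnikov and Pylyavskyy [LPP]. Speyer [Sp] proved the full Schur positivity conjecture in type A in 2026.
- Le and Nguyen [LN] extended Speyer's theorem to Newell–Littlewood numbers. These are the symplectic and orthogonal multiplicities in the stable range $\ell(\lambda)+\ell(\mu)\le n$.
- Otherwise, Schur positivity was known for special families, such as multiples of a minuscule weight [CFS], and from the rank two results of Barth and Kus [BK].
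- Feigin's conjecture was known for $\mathfrak{sl}_2$, in the rank two cases of [BK], and for special weights, such as $\lambda\gg\mu$ in type A (see [Fo], [FlFL]). To my knowledge it was open even for $\mathfrak{sl}_4$.

### New results

In types A and C, let $R^\circ$ be the set of positive roots whose coroot has the form $\alpha_i^\vee+\dots+\alpha_j^\vee$. In type A these are all the positive roots. In type C they are the roots $\varepsilon_i-\varepsilon_j$ and $2\varepsilon_i$.

**Theorem A.** *Feigin's conjecture holds for $\mathfrak{sl}_{n+1}$ and $\mathfrak{sp}_{2n}$, for all $n,\lambda,\mu$. It suffices to impose (3) for $\alpha\in R^\circ$.*

**Theorem B.** *Let $\mathfrak g=\mathfrak{sl}_{n+1}$ or $\mathfrak{sp}_{2n}$. Suppose $\lambda+\mu=\lambda'+\mu'$ and (1) holds for all $\alpha\in R^\circ$. Then there is a surjection of graded $\mathfrak g[t]$-modules*
$$V(\lambda')*V(\mu')\twoheadrightarrow V(\lambda)*V(\mu).$$
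*In particular, the Schur positivity conjecture holds for $\mathrm{Sp}_{2n}$.*

In type A, Theorem B is a graded refinement of Speyer's theorem, with an independent proof.

**Theorem C.** *Let $G$ be of type A, B, C or D. Let $\lambda,\mu,\lambda',\mu'$ be dominant integral weights with*
$$\lambda'=(1-\theta)\lambda+\theta\mu,\qquad \mu'=\theta\lambda+(1-\theta)\mu$$
*for some $\theta\in[0,1]$. Then $V(\lambda)\otimes V(\mu)$ embeds in $V(\lambda')\otimes V(\mu')$. In particular, Schur log-concavity holds for all classical groups.*

Section 7 gives consequences for truncated Weyl modules and for symplectic branching. We do not treat the exceptional groups, and we do not prove the two conjectures in full for types B and D.

### Method and credit

We filter $(V(\lambda)\otimes V(\mu))^*$ by order of vanishing along the diagonal of $G/B\times G/B$. The leading terms lie in a space that depends only on $\lambda+\mu$. We determine which leading terms occur by $L^2$ extension, which reduces the problem to the convergence of explicit integrals over $\mathfrak g/\mathfrak b$.

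The use of fractional powers of sections as weights comes from Siu's work on plurigenera [Si]. Anticanonical sections that vanish maximally along the diagonal were introduced by Lakshmibai, Mehta and Parameswaran [LMP] to study Wahl's conjecture. The products of minors in Section 4 are modelled on the Frobenius splittings of Lauritzen–Thomsen [LT] and Thomsen [Th].

Besides standard facts, we use the following three results.

**(OT) $L^2$ extension** ([OT]; in this form, [Si, Theorem 3.1]). Let $Y$ be a Stein manifold and $z$ a bounded holomorphic function with $dz\ne0$ on $Y_0=\{z=0\}$. Let $L$ be a line bundle with a singular Hermitian metric whose local weights are plurisubharmonic. If $u\in H^0(Y_0,K_{Y_0}\otimes L)$ is square integrable, then $u\wedge dz$ extends to a square integrable holomorphic section of $K_Y\otimes L$.

**(SC) Semicontinuity** (Varchenko; see [DK]). Let $P_\tau$ be a holomorphic family of polynomials. Suppose $|P_0|^{-2c}$ is integrable near $0$ for all $c\in(0,1)$. Then, for each $c\in(0,1)$, the function $|P_\tau|^{-2c}$ is integrable near $0$ for small $\tau$.

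**(PBW) The Feigin–Fourier–Littelmann relations** [FFL1, FFL2]. Filter $V(\lambda)$ by the subspaces $U_{\le k}(\mathfrak n^-)v_\lambda$. Write $\operatorname{gr}V(\lambda)=S(\mathfrak g/\mathfrak b)/J(\lambda)$, where $\mathfrak b=\mathfrak h\oplus\mathfrak n^+$. In types A and C, the ideal $J(\lambda)$ is the smallest $\mathfrak n^+$-stable ideal containing $f_\alpha^{\lambda(\alpha^\vee)+1}$ for all $\alpha\in R^\circ$.

Throughout, $\lesssim$ and $\gtrsim$ denote inequalities up to a positive constant.

## 2. Symbols along the diagonal

Let $X=G/B$, with base point $o$ and dimension $N$. Let $L_\lambda$ be the line bundle whose sections are the functions on $G$ with $f(gb)=\lambda(b)f(g)$. Then $H^0(X,L_\lambda)=V(\lambda)^*$ and $K_X=L_{-2\rho}$.

Put $M=X\times X$ and $L_{\lambda,\mu}=L_\lambda\boxtimes L_\mu$. Let $I_k(\lambda,\mu)\subset H^0(M,L_{\lambda,\mu})$ be the $G$-submodule of sections vanishing to order at least $k$ along the diagonal $\Delta$. The *symbol* of $F\in I_k(\lambda,\mu)$ is
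$$\sigma_k(F)(g,\xi)=\lim_{z\to0}z^{-k}F(g\exp(z\xi),g),\qquad g\in G,\ \xi\in\mathfrak g.$$
It depends only on the class of $\xi$ in $\mathfrak g/\mathfrak b$, and it is a section of $L_{\lambda+\mu}\otimes S^k\Omega_X$. Set
$$\Sigma_k(\lambda,\mu)=\sigma_k\big(I_k(\lambda,\mu)\big)\subset H^0(X,L_{\lambda+\mu}\otimes S^k\Omega_X).$$

The kernel of $\sigma_k$ is $I_{k+1}$. Exchanging the two factors of $M$ multiplies $\sigma_k$ by $(-1)^k$. Hence
$$\bigoplus_k\Sigma_k(\lambda,\mu)\cong_G(V(\lambda)\otimes V(\mu))^*,\qquad \Sigma_k(\lambda,\mu)=\Sigma_k(\mu,\lambda).\tag{4}$$

Now let $G$ be classical. Let $V=\mathbb C^m$ be its vector representation, with a basis $e_1,\dots,e_m$ in which $B$ is upper triangular. We take the invariant bilinear form, if there is one, to be antidiagonal. We identify $\mathfrak g/\mathfrak b$ with $\mathfrak n^-$, the strictly lower triangular matrices in $\mathfrak g$.

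Write $[i]=\{1,\dots,i\}$ and $e_I=\bigwedge_{a\in I}e_a$. Let $\varpi_i$ be the weight of $e_{[i]}$. In types A and C we have $\varpi_i=\omega_i$.

**Lemma 1.** *Let $1\le i\le j\le n$. Let $I\subset[i]$ and $J\subset\{j+1,\dots,m\}$ both have $k$ elements. Then there is $s\in\Sigma_k(\varpi_i,\varpi_j)$ such that $s(1,\xi)$ is the minor of $\xi$ with rows $J$ and columns $I$.*

*Proof.* Apply the comultiplication $\Lambda^iV\to\Lambda^{i-k}V\otimes\Lambda^kV$ to $ge_{[i]}$, and wedge the second factor with $he_{[j]}$. This gives
$$F(g,h)=\sum_{I'\subset[i],\ |I'|=k}\pm\, ge_{[i]\setminus I'}\otimes(ge_{I'}\wedge he_{[j]}).$$
The coordinates of $F$ are sections of $L_{\varpi_i,\varpi_j}$. Since $e_b\wedge e_{[j]}=0$ for $b\le i$,
$$F(\exp z\xi,1)=z^k\sum_{I'}\pm\,e_{[i]\setminus I'}\otimes\Big(\big({\textstyle\bigwedge_{b\in I'}}\xi e_b\big)\wedge e_{[j]}\Big)+O(z^{k+1}).$$
By equivariance, $F$ vanishes to order at least $k$ along all of $\Delta$. Up to sign, its coordinate at $e_{[i]\setminus I}\otimes(e_J\wedge e_{[j]})$ has the required symbol. ∎

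## 3. The lifting lemma

Let $\mathcal X$ be the deformation of $M$ to the normal bundle of $\Delta$. It is the blow-up of $M\times\mathbb C$ along $\Delta\times0$, with the strict transform of $M\times0$ removed. It is a smooth variety with maps $p:\mathcal X\to M$ and $z:\mathcal X\to\mathbb C$.

The fibre of $z$ over $0$ is the tangent bundle $TX$, and the other fibres are $M$. If $(x,y)$ are local coordinates on $M$, then $\mathcal X$ has local coordinates $(y,\xi,z)$ with $x=y+z\xi$. Two facts follow.

- For $F\in I_k(\lambda,\mu)$, the section $z^{-k}F$ of $p^*L_{\lambda,\mu}$ is regular on $\mathcal X$, and it restricts to $\sigma_k(F)$ on $TX$.
- Multiplication by $z^{-N}dz$ gives an isomorphism $p^*K_M\cong K_{\mathcal X}$.

Let $G_c$ be a compact form of $G$. Give $L_\lambda$ the metric $|f|(gB)=|f(g)|$ for $g\in G_c$. This induces metrics on all the bundles $p^*L_{\lambda,\mu}$, compatible with tensor products. Let $dV$ be the $G_c$-invariant measure on $TX$ that restricts to Lebesgue measure on the fibres.

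**Definition.** A *gauge* is a function on $\mathcal X$ given by a finite expression
$$\Phi=\prod_\nu\Big(\sum_j|z^{-k_{\nu j}}F_{\nu j}|^2\Big)^{r_\nu/2},\qquad r_\nu\in\mathbb R_{\ge0},\quad 0\ne F_{\nu j}\in I_{k_{\nu j}}(\lambda_\nu,\mu_\nu).$$
We say that $\Phi$ has *class* $\sum_\nu r_\nu(\lambda_\nu,\mu_\nu)$. A pair $(a,b)$ of real weights is *admissible* if some gauge $\Psi$ of class $(a,b)$ satisfies
$$\int_{TX}\Psi^{-2}\,dV<\infty.$$

By Hölder's inequality, the admissible pairs form a convex set.

The sum of $|F|^2$ over an orthonormal basis of $H^0(M,L_{\lambda,\mu})$ is constant. So the function $1$ is a gauge of every dominant real class. Consequently, adding dominant real weights to an admissible pair gives an admissible pair.

We will use the gauges
$$\Phi_{\lambda,\mu}=\Big(\sum_{k\ge0}\sum_F|z^{-k}F|^2\Big)^{1/2},$$
where $F$ runs over an orthonormal basis of $I_k(\lambda,\mu)$. The gauge $\Phi_{\lambda,\mu}$ has class $(\lambda,\mu)$ and is $G_c$-invariant. So for products of powers of these gauges, integrability can be tested on the single fibre $T_oX=\mathfrak g/\mathfrak b$. On that fibre,
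$$\Phi_{\lambda,\mu}(\xi)\gtrsim1+|s(1,\xi)|\qquad\text{for each }s\in\Sigma_k(\lambda,\mu).\tag{5}$$

**Lemma 2 (lifting).** *Let $\lambda,\mu$ be dominant integral weights and $s\in H^0(X,L_{\lambda+\mu}\otimes S^k\Omega_X)$. Suppose that $|s|\lesssim\Phi$ on $TX$ for some gauge $\Phi$ of class $(a,b)$, and that*
$$(\lambda-a+2\rho,\ \mu-b+2\rho)$$
*is admissible. Then $s\in\Sigma_k(\lambda,\mu)$.*

*Proof.* We may assume $s\ne0$. Let $\Psi$ be a gauge that witnesses admissibility. Then $\Phi\Psi$ has class $(\lambda+2\rho,\mu+2\rho)$.

Give $L=p^*L_{\lambda+2\rho,\mu+2\rho}$ the singular metric $|\cdot|^2(\Phi\Psi)^{-2}$. In local holomorphic frames the smooth metrics cancel. The remaining weight is a nonnegative combination of logarithms of sums of squared moduli of holomorphic functions, so it is plurisubharmonic.

We have $K_{\mathcal X}\otimes L\cong p^*L_{\lambda,\mu}$. Thus $s$ is an $L$-valued top form on $TX$. Up to a constant, its squared $L^2$ norm is
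$$\int_{TX}|s|^2(\Phi\Psi)^{-2}dV\lesssim\int_{TX}\Psi^{-2}dV<\infty.$$

Choose an affine open set $U\subset\mathcal X$ that meets $TX$, and apply (OT) to the Stein manifold $U\cap\{|z|<1\}$. The weight is locally bounded above, so the resulting section is locally square integrable along $\mathcal X\setminus U$. It therefore extends across this analytic subset. We obtain a holomorphic section $S$ of $p^*L_{\lambda,\mu}$ over $\{|z|<1\}$. Its restriction to $TX$ is $s$, because $U\cap TX$ is dense in $TX$.

The circle acts on $\mathcal X$ by $r_\vartheta:(y,\xi,z)\mapsto(y,e^{-i\vartheta}\xi,e^{i\vartheta}z)$. This action preserves $p$, and $r_\vartheta^*s=e^{-ik\vartheta}s$. Hence
$$S'=\frac1{2\pi}\int_0^{2\pi}e^{ik\vartheta}\,r_\vartheta^*S\,d\vartheta$$
also restricts to $s$.

Over $0<|z|<1$, the section $S$ is a Laurent series in $z$ with coefficients in $H^0(M,L_{\lambda,\mu})$. So $S'=z^{-k}F$ for one of these coefficients $F$. Since $z^{-k}F(y+z\xi,y)$ is holomorphic at $z=0$ with value $s$, we have $F\in I_k(\lambda,\mu)$ and $\sigma_k(F)=s$. ∎

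To prove admissibility we use the following observation. Call a continuous function $\Pi\ge0$ on $\mathbb C^d$ *critical* if

- $\Pi(\tau\xi)=|\tau|^d\,\Pi(\xi)$ for all $\tau\in\mathbb C$, and
- $\Pi^{-2c}$ is integrable near $0$ for every $c\in(0,1)$.

For a critical function $\Pi$,
$$\int_{\mathbb C^d}\max(1,\Pi)^{-2}(1+|\xi|)^{-\gamma}\,d\xi<\infty\qquad\text{for every }\gamma>0.\tag{6}$$
To see this, choose $c<1$ with $2d(1-c)<\gamma$, use $\max(1,\Pi)\ge\Pi^c$, and integrate in polar coordinates.

## 4. Admissibility in types A and C

**Proposition 3.** *Let $G=\mathrm{SL}_{n+1}$ or $\mathrm{Sp}_{2n}$. For $1\le q\le n$ and $0\le c<1$, the pair*
$$\big(2\rho-\tfrac cn\rho,\ \ 2\rho-c\,\omega_q\big)$$
*is admissible. In particular, $(2\rho,2\rho)$ is admissible.*

*Proof.* In both types, the entries $\xi_{ab}$ with $1\le b<a\le m$ and $a+b\le2n+1$ are linear coordinates on $\mathfrak n^-$. In type C the remaining entries are given by $\xi_{ab}=\pm\xi_{m+1-b,\,m+1-a}$.

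For $3\le l\le2n+1$, let $M_l$ be the minor of $\xi$ whose antidiagonal consists of the coordinates $\xi_{ab}$ with $a+b=l$. Its columns are the $b$ with $\max(1,l-m)\le b<l/2$, and its rows are the corresponding numbers $l-b$. Put $P=\prod_lM_l$. This polynomial is homogeneous of degree $N$.

*Step 1: $|P|$ is critical.* Give $\xi_{ab}$ the weight $(a-b)^2$. This is compatible with the identifications in type C. By the rearrangement inequality, the antidiagonal term is the unique term of maximal weight in $M_l$. So the unique term of maximal weight in $P$ is, up to sign, the product of all $N$ coordinates.

Rescaling the coordinates by these weights gives a polynomial family $P_\tau$ with $P_0=\pm\prod\xi_{ab}$. For $\tau\ne0$, the polynomial $P_\tau$ differs from $P$ by a scalar and a diagonal change of variables. Now apply (SC).

*Step 2: gauges that dominate $P$.* The minor $M_{2i+1}$ uses columns $\le i$ and rows $>i$. The minor $M_{2i+2}$ uses columns $\le i$ and rows $>i+1$. By Lemma 1, (4) and (5),
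$$\Phi_{\omega_i,\omega_i}\gtrsim1+|M_{2i+1}|,\qquad \Phi_{\omega_u,\omega_v}\gtrsim1+|M_{2i+2}|\quad\text{for all }u,v\in\{i,i+1\}.$$

Fix $j,j'\in[n]$. For $1\le i<n$, put $u_i=i$ if $i<j$, and $u_i=i+1$ otherwise. Define $v_i$ in the same way from $j'$. The gauge
$$\Psi=\prod_{i=1}^n\Phi_{\omega_i,\omega_i}\prod_{i=1}^{n-1}\Phi_{\omega_{u_i},\omega_{v_i}}$$
has class $(2\rho-\omega_j,\,2\rho-\omega_{j'})$, and $\Psi\gtrsim\max(1,|P|)$.

Lemma 1 with $k=1$ also gives $\prod_i\Phi_{\omega_i,\omega_i}\gtrsim1+|\xi|$, and this gauge has class $(\rho,\rho)$. By (6), the pair
$$(2\rho-\omega_j+\gamma\rho,\ \ 2\rho-\omega_{j'}+\gamma\rho)$$
is admissible for every $\gamma>0$.

*Step 3: averaging.* Take $\gamma=(1-c)/n$. Average these pairs with $j$ uniformly distributed. Let $j'$ equal $q$ with probability $c$, and be uniformly distributed with probability $1-c$. The average is $(2\rho-\frac cn\rho,\ 2\rho-c\,\omega_q)$, which is admissible by convexity. ∎

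## 5. Proofs of Theorems A and B

Let $D_k(\lambda)\subset S^k(\mathfrak g/\mathfrak b)^*$ be the $B$-stable space of degree $k$ terms at $o$ of those sections of $L_\lambda$ that vanish to order at least $k$ at $o$.

The section given by $\ell\in V(\lambda)^*$ has the expansion $\sum_j\ell(\xi^jv_\lambda)/j!$ at $\exp\xi$, for $\xi\in\mathfrak n^-$. It vanishes to order at least $k$ exactly when $\ell$ kills $U_{\le k-1}(\mathfrak n^-)v_\lambda$. Therefore
$$D_k(\lambda)=\big(J(\lambda)\cap S^k(\mathfrak g/\mathfrak b)\big)^\perp.\tag{7}$$

**Theorem 4.** *Let $G=\mathrm{SL}_{n+1}$ or $\mathrm{Sp}_{2n}$. A section $s\in H^0(X,L_{\lambda+\mu}\otimes S^k\Omega_X)$ lies in $\Sigma_k(\lambda,\mu)$ if and only if*
$$s(g,\cdot)\in D_k(\lambda)\cap D_k(\mu)\qquad\text{for all }g\in G.$$

*Proof.* If $s=\sigma_k(F)$, then $s(g,\cdot)$ is the degree $k$ term at $o$ of the section $h\mapsto F(gh,g)$ of $L_\lambda$. So it lies in $D_k(\lambda)$. By (4) it also lies in $D_k(\mu)$.

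Conversely, let $s\ne0$ satisfy the condition. Let $\mathcal C$ be the set of classes of gauges $\Phi$ with $|s|\lesssim\Phi$ on $TX$. Taking weighted geometric means shows that $\mathcal C$ is convex. For a dominant integral weight $\eta$, consider the statement
$$su\in\Sigma_k(\lambda,\mu+\eta)\qquad\text{for all }u\in H^0(X,L_\eta).\tag{$*_\eta$}$$
We must prove $(*_0)$.

Note that $(*_\eta)$ implies $(\lambda,\mu+\eta)\in\mathcal C$. Indeed, let $(u_j)$ be an orthonormal basis of $H^0(X,L_\eta)$ and choose $F_j$ with symbol $su_j$. The gauge $(\sum_j|z^{-k}F_j|^2)^{1/2}$ restricts on $TX$ to a constant multiple of $|s|$.

*Step 1: $(*_\kappa)$ holds for $\kappa=r\rho$ with $r\gg0$.* Let $\mathcal F\subset V(\lambda)^*\otimes\mathcal O_X$ be the homogeneous subbundle whose fibre at $y$ consists of the sections vanishing to order at least $k$ at $y$. Then
$$H^0(X,\mathcal F\otimes L_{\mu+\kappa})=I_k(\lambda,\mu+\kappa).$$
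The symbol maps $\mathcal F$ onto the homogeneous subbundle $\mathcal D\subset L_\lambda\otimes S^k\Omega_X$ with fibre $D_k(\lambda)$. By Serre vanishing, this map becomes surjective on global sections after twisting by $L_{\mu+\kappa}$, for $r\gg0$. Each $su$ is a section of $\mathcal D\otimes L_{\mu+\kappa}$, so $(*_\kappa)$ holds.

Exchanging $\lambda$ and $\mu$ and using (4), we may also assume that $(\lambda+\kappa,\mu)\in\mathcal C$.

*Step 2: if $\eta(\alpha_q^\vee)\ge1$, then $(*_\eta)$ implies $(*_{\eta-\omega_q})$.* Both $(\lambda,\mu+\eta)$ and $(\lambda+\kappa,\mu)$ lie in $\mathcal C$. By convexity,
$$(a,b)=\big(\lambda+\tau\kappa,\ \mu+(1-\tau)\eta\big)\in\mathcal C\qquad\text{for }0<\tau<1.$$

Let $u\in H^0(X,L_{\eta-\omega_q})$. Since $|u|$ is bounded, $|su|$ is dominated by a gauge of class $(a,b)$. We apply Lemma 2 to $su$ and the weights $(\lambda,\ \mu+\eta-\omega_q)$. This requires admissibility of
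$$(2\rho-\tau\kappa,\ \ 2\rho-\omega_q+\tau\eta).$$
For small $\tau>0$, this pair is obtained by adding dominant real weights to
$$\big(2\rho-\tfrac{1-\tau}n\rho,\ \ 2\rho-(1-\tau)\omega_q\big),$$
which is admissible by Proposition 3. Thus $(*_{\eta-\omega_q})$ holds.

Starting from $\eta=\kappa$ and repeating Step 2 gives $(*_0)$. ∎

**Proof of Theorem A.** Let $W=\bigoplus_kW_k$ be the graded module defined by (2), together with (3) for $\alpha\in R^\circ$.

First, the fusion product satisfies (2), and it satisfies (3) for all $\alpha>0$. To see this, consider the tensor product of evaluation modules:

- The ideal $(t-t_1)(t-t_2)\mathfrak g[t]$ acts by zero.
- The generator is killed by $\mathfrak n^+[t]$, and $\mathfrak h[t]$ acts on it by scalars.
- Each operator $f_\alpha\otimes(t-t_i)$ acts on one tensor factor only.

Passing to top degree terms gives the relations. So $W$ surjects onto $V(\lambda)*V(\mu)$, and it suffices to prove $\dim W\le\dim V(\lambda)\dim V(\mu)$.

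The ideal $t^2\mathfrak g[t]$ kills $v$, so it kills $W$. Thus the operators in $\mathfrak g\otimes t$ commute on $W$, and
$$W_k=S^k(\mathfrak g\otimes t)\,U(\mathfrak g)v=U(\mathfrak g)\,S^k(\mathfrak g\otimes t)v.$$
The space $U(\mathfrak g)v$ is finite-dimensional by (2). So $W_k$ is a finite-dimensional $G$-module, spanned by the vectors $g\cdot(\xi\otimes t)^kv$. Hence the linear map
$$W_k^*\to H^0(X,L_{\lambda+\mu}\otimes S^k\Omega_X),\qquad \ell\mapsto s_\ell,\quad s_\ell(g,\xi)=\ell\big(g\cdot(\xi\otimes t)^kv\big),$$
is injective.

Since $(\mathfrak b\otimes t)v=0$, the action of $\mathfrak g\otimes t$ on $v$ defines a map $S(\mathfrak g/\mathfrak b)\to W$. Its kernel is an $\mathfrak n^+$-stable ideal. By (3), the kernel contains $f_\alpha^{\lambda(\alpha^\vee)+1}$ and $f_\alpha^{\mu(\alpha^\vee)+1}$ for all $\alpha\in R^\circ$. By (PBW), it contains $J(\lambda)+J(\mu)$.

It follows from (7) that $s_\ell(g,\cdot)\in D_k(\lambda)\cap D_k(\mu)$ for all $g$. Theorem 4 gives $s_\ell\in\Sigma_k(\lambda,\mu)$. Summing over $k$ and using (4), we obtain $\dim W\le\dim V(\lambda)\dim V(\mu)$. ∎

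**Proof of Theorem B.** Since $\lambda+\mu=\lambda'+\mu'$, condition (1) says that
$$\min\{\lambda(\alpha^\vee),\mu(\alpha^\vee)\}\le\min\{\lambda'(\alpha^\vee),\mu'(\alpha^\vee)\}\qquad(\alpha\in R^\circ).$$
So the generator of $V(\lambda)*V(\mu)$ satisfies the defining relations of $V(\lambda')*V(\mu')$ given by Theorem A. This gives the surjection, and it splits over $\mathfrak g$. ∎

## 6. The orthogonal groups and Theorem C

Give $V=\mathbb C^m$ the symmetric form with $\langle e_a,e_b\rangle=1$ if $a+b=m+1$, and $0$ otherwise. Put $Q(w)=\langle w,w\rangle$. Lengths, distances and orthogonal complements refer to the Hermitian metric in which the $e_a$ are orthonormal. Set
$$r=\lfloor(m-1)/2\rfloor,\qquad d_i=\min(2,m-2i)\quad(1\le i\le r).$$
Then $2\rho=\sum_id_i\varpi_i$ and $\dim\mathfrak n^-=\sum_ii\,d_i$.

Let $V_a=\operatorname{span}(e_{a+1},\dots,e_{m-a})$. For $\xi\in\mathfrak n^-$, let $w_a$ be the projection of $\xi e_a$ to $V_a$. The vectors $w_1,\dots,w_r$ are linear coordinates on $\mathfrak n^-$. Define
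$$P_i(\xi)=|e_1\wedge\dots\wedge e_i\wedge\xi e_1\wedge\dots\wedge\xi e_i|,$$
$$\Pi_m(\xi)=|w_1|^{d_1-1}\,|Q(w_1)|^{1/2}\prod_{i=2}^rP_i(\xi)^{d_i}.$$

**Lemma 5.** *For every $m\ge3$, the function $\Pi_m$ is critical.*

*Proof.* Its degree is $\sum_i i\,d_i=\dim\mathfrak n^-$. We prove integrability by induction on $m$.

For $m=3$ we have $\Pi_3=|w_1|$. For $m=4$ and $w_1=(\zeta,\zeta')$ we have $\Pi_4\ge|\zeta\zeta'|$. Both are critical.

Let $m\ge5$ and $0<c<1$. Write $\xi=(w,\xi')$, where $w=w_1$ and $\xi'\in\mathfrak{so}(V_1)$ is the central submatrix. Put $y=\xi'e_2=w_2$. For $2\le i\le r$, put
$$P_i'=|e_2\wedge\dots\wedge e_i\wedge\xi'e_2\wedge\dots\wedge\xi'e_i|,$$
and let $E_i\subset V_1$ be the span of the vectors in this wedge product. Set $E_1=0$ and $E_{r+1}=V_1$. Since $P_2'=|y|$,
$$\Pi_{m-2}(\xi')=|y|^{-1}|Q(y)|^{1/2}\prod_{i=2}^r(P_i')^{d_i}.$$
By induction this is nonzero for almost all $\xi'$. Fix such a $\xi'$.

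The orthogonal complement of $E_i$ in $E_{i+1}$ then has dimension $d_i$. Decompose $w=u_1+\dots+u_r$ accordingly, and write $u_1=\zeta e_2+\zeta'y/|y|$. Then $(\zeta,\zeta',u_2,\dots,u_r)$ are unitary coordinates for $w$.

Projecting away from $e_m$ gives
$$P_i\ge P_i'\operatorname{dist}(w,E_i)\ge P_i'\,|u_i|\qquad(2\le i\le r).$$
Therefore
$$\Pi_m(\xi)\ge|\zeta|\,|Q(w)|^{1/2}\prod_{i=2}^r|u_i|^{d_i}\prod_{i=2}^r(P_i')^{d_i}.$$

As a polynomial in $\zeta'$, the function $Q(w)$ is quadratic with leading coefficient $Q(y)/|y|^2$. Factor it into linear terms and apply the Cauchy–Schwarz inequality. This gives
$$\int_{|\zeta'|\le1}|Q(w)|^{-c}\,d\zeta'\lesssim\big(|Q(y)|/|y|^2\big)^{-c},$$
with a constant that depends only on $c$.

The functions $|\zeta|^{-2c}$ on $\mathbb C$ and $|u_i|^{-2cd_i}$ on $\mathbb C^{d_i}$ are integrable over the unit ball. Hence
$$\int_{|w|\le1}\Pi_m(w,\xi')^{-2c}\,dw\lesssim\Pi_{m-2}(\xi')^{-2c},$$
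uniformly in $\xi'$. The right side is integrable near $0$ by induction. ∎

**Lemma 6.** *For $1\le a\le r$, there is $s\in\Sigma_2(\varpi_a,\varpi_a)$ with $s(1,\xi)=Q(w_a)$.*

*Proof.* Let $\iota:\Lambda^aV\to V$ be contraction with $e_1^*\wedge\dots\wedge e_{a-1}^*$. Then
$$F(g,h)=\big\langle\iota(ge_{[a]}),\ \iota(he_{[a]})\big\rangle$$
is a section of $L_{\varpi_a,\varpi_a}$. For lower unitriangular $g$ we have $\iota(ge_{[a]})=\pm ge_a$, with a fixed sign. So for lower unitriangular $h\in G$ and $\xi\in\mathfrak n^-$,
$$F(h\exp z\xi,h)=\langle\exp(z\xi)e_a,e_a\rangle=-\tfrac12z^2\langle\xi e_a,\xi e_a\rangle+O(z^3).$$
Moreover $\langle\xi e_a,\xi e_a\rangle=Q(w_a)$. Thus $F$ vanishes to order at least $2$ along a dense open subset of $\Delta$, and hence along all of $\Delta$. Take $s=-2\sigma_2(F)$. ∎

**Proposition 7.** *For $G=\mathrm{Spin}_m$ with $m\ge5$, the pair $(2\rho,2\rho)$ is admissible.*

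*Proof.* Put $\Phi_i=\Phi_{\varpi_i,\varpi_i}$. The gauge $\Psi=\prod_i\Phi_i^{d_i}$ has class $(2\rho,2\rho)$. We show that $\Psi^{-2}$ is integrable on $\mathfrak n^-$.

Let $\xi^{(a)}=(w_a,\dots,w_r)$ be the central submatrix of $\xi$ of size $m-2a+2$, and put $\Pi^{(a)}=\Pi_{m-2a+2}(\xi^{(a)})$. Lemmas 1 and 6, together with (5), give
$$\Phi_a\gtrsim1+|w_a|+|Q(w_a)|,\qquad \Phi_i\gtrsim1+P_{i-a+1}(\xi^{(a)})\quad(i>a).$$

For $|w_a|\ge1$ it follows that
$$\Phi_a^{d_a}\gtrsim|w_a|^{d_a-1/2}|Q(w_a)|^{1/2}.$$
When $d_a=1$, this uses the fact that $w_a$ is a scalar, so that $|Q(w_a)|=|w_a|^2$. Since every $\Phi_i\gtrsim1$, we obtain
$$\Psi\gtrsim|w_a|^{1/2}\max(1,\Pi^{(a)})\qquad\text{whenever }|w_a|\ge1.\tag{8}$$

Use the norm $\|\xi\|=\max_a|w_a|$, and put $\delta=1/(4N)$. The region $\|\xi\|\le1$ contributes a finite amount to the integral. We divide the rest into regions $Z_1,\dots,Z_r$. A point $\xi$ lies in $Z_a$ if $a$ is the least index with
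$$|w_a|\ge\|\xi\|^{\delta^{r-a}}.$$
Such an index exists, since any $a$ with $|w_a|=\|\xi\|$ satisfies the inequality. On $Z_a$ we have
$$|w_b|\le|w_a|^\delta\quad(b<a),\qquad |w_a|\ge\max(1,\|\xi^{(a)}\|)^{\delta^r}.$$

Apply (8) and integrate first over $w_1,\dots,w_{a-1}$. This contributes a factor $\lesssim|w_a|^{2N\delta}=|w_a|^{1/2}$, which leaves the integrand $|w_a|^{-1/2}\max(1,\Pi^{(a)})^{-2}$. Therefore
$$\int_{Z_a}\Psi^{-2}\,d\xi\lesssim\int\max(1,\Pi^{(a)})^{-2}\,(1+\|\xi^{(a)}\|)^{-\delta^r/2}\,d\xi^{(a)}.$$
This is finite by Lemma 5 and (6). ∎

**Proof of Theorem C.** Let $0\ne s\in\Sigma_k(\lambda,\mu)$. By (4), there are $F\in I_k(\lambda,\mu)$ and $F'\in I_k(\mu,\lambda)$, both with symbol $s$. The gauge
$$\Phi=|z^{-k}F|^{1-\theta}\,|z^{-k}F'|^{\theta}$$
has class $(\lambda',\mu')$ and equals $|s|$ on $TX$.

By Propositions 3 and 7, the pair $(2\rho,2\rho)$ is admissible in every classical type. Lemma 2 therefore gives $s\in\Sigma_k(\lambda',\mu')$. So $\Sigma_k(\lambda,\mu)\subset\Sigma_k(\lambda',\mu')$ for all $k$. The theorem follows from (4) and complete reducibility. ∎

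## 7. Three consequences

### Truncated Weyl modules

Let $W(\pi,2)$ be the module defined by (2) alone, with $\pi$ in place of $\lambda+\mu$. It is the local Weyl module of $\mathfrak g[t]/t^2\mathfrak g[t]$. Let $i_1<i_2<\cdots$ be the indices $i$ for which $\pi(\alpha_i^\vee)$ is odd, and put $\beta=\omega_{i_1}-\omega_{i_2}+\omega_{i_3}-\cdots$.

**Corollary 8.** *In types A and C,*
$$W(\pi,2)\cong V\big(\tfrac{\pi+\beta}2\big)*V\big(\tfrac{\pi-\beta}2\big).$$

In type A this is a conjecture of Chari (see [Fo], [FlFL]).

*Proof.* The vector $(f_\alpha\otimes t)^kv$ is killed by $e_\alpha$, and its weight takes the value $\pi(\alpha^\vee)-2k$ on $\alpha^\vee$. It lies in a finite-dimensional $\mathfrak g$-module, so it vanishes when $2k>\pi(\alpha^\vee)$. Since $|\beta(\alpha^\vee)|\le1$ for $\alpha\in R^\circ$, this is relation (3) for those roots. Apply Theorem A. ∎

### Symplectic branching

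Let $p=p_1+p_2=p_1'+p_2'$, with all summands positive. Let $D_j$, $D_j'$ and $E$ be Young diagrams with at most $n$ columns, and with at most $p_j$, $p_j'$ and $p$ rows respectively. Write $D^t$ for the transpose of $D$. Put
$$x_0=p_1-p_2,\qquad x_i=(D_1^t)_i-(D_2^t)_i\quad(1\le i\le n),$$
and define $x_i'$ in the same way from the primed data.

**Corollary 9.** *Suppose that $D_1^t+D_2^t=D_1'^{\,t}+D_2'^{\,t}$ and that $|x_i'-x_j'|\le|x_i-x_j|$ for $0\le i<j\le n$. Then the irreducible $\mathrm{Sp}_{2p}$-module $V(E)$ satisfies*
$$\big[V(E):V(D_1)\boxtimes V(D_2)\big]_{\mathrm{Sp}_{2p_1}\times\mathrm{Sp}_{2p_2}}\le\big[V(E):V(D_1')\boxtimes V(D_2')\big]_{\mathrm{Sp}_{2p_1'}\times\mathrm{Sp}_{2p_2'}}.$$

*Proof.* By the Main Theorem of [HLLS], the left side is the multiplicity of $V(\nu)$ in $V(\lambda)\otimes V(\mu)$ for $\mathrm{Sp}_{2n}$, where
$$\lambda_i=p_1-(D_1^t)_{n+1-i},\qquad \mu_i=p_2-(D_2^t)_{n+1-i},\qquad \nu_i=p-(E^t)_{n+1-i}.$$
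The right side has the same description with the primed data. Since $\lambda_i-\mu_i=x_0-x_{n+1-i}$, the hypotheses are exactly those of Theorem B. ∎

### Spin representations

**Corollary 10.** *The Schur positivity conjecture holds for $\mathrm{Spin}_{2n+1}$ whenever all four weights lie in $(\frac12+\mathbb Z)^n$.*

*Proof.* Let $\omega=(\frac12,\dots,\frac12)$. Weyl's character formula gives $\chi^B_{a+\omega}=\chi^B_\omega\,\chi^C_a$ for every partition $a$ with at most $n$ parts. Condition (1) is the same in types B and C. Apply Theorem B to the four weights with $\omega$ subtracted. We obtain integers $c_a\ge0$ such that
$$\chi^B_{\lambda'}\chi^B_{\mu'}-\chi^B_\lambda\chi^B_\mu=(\chi^B_\omega)^2\sum_ac_a\,\chi^C_a=\sum_ac_a\,\chi^B_\omega\,\chi^B_{a+\omega}.$$
The right side is the character of a representation. ∎
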